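\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\title[Vanishing outside the cuspidal range]
{Vanishing of the mod $p$ cohomology of $\mathrm{GL}_n$ over $\mathbf Q$ outside the cuspidal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\fm{\mathfrak m}
\newcommand\fM{\mathfrak M}
\newcommand\fn{\mathfrak n}
\newcommand\fg{\mathfrak g}
\newcommand\fu{\mathfrak u}
\newcommand\fb{\mathfrak b}
\newcommand\fz{\mathfrak z}
\newcommand\bA{\mathbb A}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bR{\mathbf R}
\newcommand\bZ{\mathbf Z}
\newcommand\cC{\mathcal C}
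\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\begin{abstract}
Let $p>24n$. We prove that a mod $p$ Hecke eigenclass for a neat congruence subgroup of $\GL_n(\bZ)$ lies in the cuspidal range of degrees whenever its Galois representation is irreducible and generic at one prime. The level, the weight, and the behavior at $p$ are arbitrary. For $p$ beyond a bound depending only on $n$, irreducibility alone suffices. This settles the vanishing conjecture of Calegari and Geraghty for $\GL_n$ over $\bQ$ at such primes.
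\end{abstract}

\maketitle

\section{Introduction}

For a neat open subgroup $K\subset \GL_n(\wh\bZ)$, consider the manifold
\[
X_K=\GL_n(\bQ)\backslash \GL_n(\bA)/K\SO(n)\bR_{>0}.
\]
Its dimension is $d_n-1$, where $d_n\coloneqq n(n+1)/2$. Cusp forms contribute to its cohomology only in the \emph{cuspidal range}
\[
b_n\le i\le t_n,\qquad b_n\coloneqq\lfloor n^2/4\rfloor,\quad t_n\coloneqq\lfloor (n+1)^2/4\rfloor-1=d_n-1-b_n.
\]

Let $p$ be a prime and let $\cV$ be the local system attached to a finite-dimensional smooth $\ov\bF_p$-representation of $K$. To a system $\fm$ of Hecke eigenvalues in $H^*(X_K,\cV)$, Scholze \cite{Sch} attaches a semisimple representation
\[
\rho_\fm\colon \Gamma\coloneqq\Gal(\ov\bQ/\bQ)\to\GL_n(\ov\bF_p).
\]
We call $\rho_\fm$ \emph{generic} at an unramified prime $\ell\ne p$ if the eigenvalues $\alpha_1,\dots,\alpha_n$ of $\rho_\fm(\Frob_\ell)$ satisfy $\alpha_i\ne\ell\alpha_j$ for $i\ne j$.

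Calegari and Geraghty \cite[Conjecture B]{CG} predict that $H^*(X_K,\cV)_\fm$ lives in the cuspidal range if $\rho_\fm$ is irreducible; see also \cite{Em}. The Borel--Serre bound on the cohomological dimension and duality give the range $n-1\le i\le\binom n2$, which is enough for $n\le3$. We know of no proof in the literature for any $n\ge4$.

For Shimura varieties, the predicted range is the middle degree, and much more is known. Caraiani and Scholze \cite{CS,CS2} treated generic eigensystems of unitary groups. For Harris--Taylor varieties, Koshikawa \cite{Ko} deduced from Boyer's work \cite{Boyer} a partial vanishing range under irreducibility alone. We will use the following case of a theorem of Yang and Zhu.

\begin{thm}[\cite{YZ}]\label{YZ}
Let $X$ be a locally symmetric space of neat level for $\Sp_{2g}$ over $\bQ$, and let $p>2g$. Let $\fM$ be a mod $p$ eigensystem. Suppose that, at some prime $\ell\ne p$ of hyperspecial level, no root of $\SO_{2g+1}$ takes the value $\ell$ on the Satake parameter of $\fM$. Then $H^i(X,\ov\bF_p)_\fM=0$ for $i<d_g$, and $H^i_c(X,\ov\bF_p)_\fM=0$ for $i>d_g$.
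\end{thm}

These results rest on algebraic geometry, which is not available for $X_K$. Our main theorem is the following.

\begin{thm}\label{main}
Suppose that $p>24n$ and that $\rho_\fm$ is irreducible and generic at some prime. Then $H^i(X_K,\cV)_\fm=0$ unless $b_n\le i\le t_n$.
\end{thm}

For large $p$, we obtain the conjecture with no further hypothesis.

\begin{thm}\label{large}
There is a constant $C(n)$, depending only on $n$, such that the conclusion of Theorem \ref{main} holds whenever $p>C(n)$ and $\rho_\fm$ is irreducible.
\end{thm}

\begin{proof}
If $\rho_\fm$ is nowhere generic, then, by Chebotarev, the mod $p$ cyclotomic character $\omega$ is a character of $H=\rho_\fm(\Gamma)$ that is trivial on scalars. By \cite[Theorem 0.2]{LP} and irreducibility, $H$ has normal subgroups $H_2\subset H_1$ with $H_2$ abelian, $H_1/H_2$ perfect, and $[H:H_1]\le J(n)$. As $H$ permutes the isotypic spaces of $H_2$, the number of conjugates of any $x\in H_2$ divides $n!$. Their product is a scalar, so $\omega(x)^{n!}=1$. Hence $p-1\le n!\,J(n)$. For larger $p>24n$, apply Theorem \ref{main}.
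\end{proof}

\begin{exam}
Let $n\ge4$ and $p>C(n)$. Every mod $p$ eigenclass in degree $\binom n2$, the degree computed by modular symbols, has a reducible Galois representation. If $\rho_\fm$ is irreducible, then $R\Gamma(X_K,\bZ_p)_\fm$ is represented by a complex of free modules in degrees $[b_n,t_n]$. This is the form of the conjecture used in the patching argument of \cite{CG}.
\end{exam}

\begin{rem}
Like the construction of $\rho_\fm$ over $\bQ$ in \cite{Sch}, our proof uses Arthur's classification for symplectic groups \cite{Ar}, and so relies on whatever that work assumes. We prove nothing for $p\le24n$ or for other base fields.
\end{rem}

The idea is to move a class of too high a degree into the middle degree of a Siegel variety through the boundary, as in \cite{ACC}. There it is congruent to a cusp form, and Ribet's method \cite{Ri} produces Selmer classes that should not exist. The degree shifts come from Bruhat cells at $p$. If $\fm$ is not ordinary, $\Sp_{2n}$ offers only the two extreme shifts, and neither is of use. We therefore pass to $\Sp_{14n}$ and add an auxiliary ordinary representation $\tau$ of dimension $6n$, which lets us adjust the shift in steps of one. The relevant Selmer set is then cut out by nonlinear equations with values in $H^2(\wedge^2\tau)$. Its expected dimension is negative exactly because the original degree exceeds $t_n$, and we show that it is empty after a sufficiently general twist.

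The twists are ramified at Taylor--Wiles primes. We handle them with ultrafilters as in \cite{Sch2}, and with Selmer groups over local fields of characteristic $p$ as in \cite{SW}. The use of weights to exclude Eisenstein series is taken from \cite{ACC}.

\section{Preliminaries}

\subsection{Setting}
We write $\Gamma_v\subset\Gamma$ for a decomposition group and $c$ for complex conjugation. As in \cite{ACC}, uniformizers correspond to geometric Frobenius elements, and ordinary representations are upper triangular. Let $\cO$ be the ring of integers of a finite extension of $\bQ_p$, with uniformizer $\varpi$ and residue field $k$. Put $D=\cO[1/p]/\cO$.

Let $M$ be a product of general linear and symplectic groups. Form its locally symmetric spaces $X^M_K$ using a full maximal compact subgroup and the split center. Let $\cC(M)=\varinjlim_K R\Gamma(X_K^M,D)$, a complex of smooth $M(\bA_f)$-modules. For a parabolic subgroup $P$ of $G=\Sp_{2g}$ with Levi factor $M$, put
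\[
\cC(P)=\Ind_{P(\bA_f)}^{G(\bA_f)}\cC(M).
\]
This computes the cohomology of the closed $P$-stratum of the Borel--Serre boundary. The cohomology $\cC(\partial)$ of the whole boundary is the homotopy limit of the $\cC(P)$ over the proper standard parabolic subgroups. See \cite[\S3]{NT1} for the Hecke actions on the strata.

If $M=\prod_j\GL_{n_j}\times\Sp_{2n_0}$, a mod $p$ eigensystem of $M$ gives, by \cite{Sch}, representations $\sigma_j$ of dimension $n_j$ and $\sigma_0$ of dimension $2n_0+1$. We twist the $\sigma_j$ by powers of $\omega$, depending on $P$, so that the induced eigensystem of $G$ has the Galois representation $\sigma_0\oplus\bigoplus_j(\sigma_j\oplus\sigma_j^\vee)$. The resulting tuple is called the \emph{parameter} of the eigensystem.

\subsection{Ordinary parts}
Let $Q=LU_Q$ be a parabolic subgroup containing the diagonal torus, where $L$ is a product of general linear groups, called blocks. Let $p_j\in L(\bQ_p)$ be the scalar $p$ in the $j$-th block. For a complex $\pi$ of smooth torsion modules, let $\Ord_Q\pi$ be obtained from $R\Gamma(U_Q(\bZ_p),\pi)$ by inverting the Hecke operator of a strictly contracting product of the $p_j^{\pm1}$. It is a complex of smooth $L(\bQ_p)$-modules.

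Let $K_L\subset L(\bZ_p)$ be the principal congruence subgroup of level $p^f$, $f\ge1$, and let $K_p$ be the preimage of $U_Q(\bZ/p^f)$. Let $V_\lambda$ be a lattice in an irreducible algebraic representation, and let $W$ be the torsion-free quotient of its $U_Q$-coinvariants. Hida's control theorem \cite[\S2.2]{CN} states that
\begin{equation}\label{control}
R\Gamma(K_p,\pi\otimes V_\lambda)^{\mathrm{ord}}\cong R\Gamma(K_L,\Ord_Q\pi\otimes W),
\end{equation}
where the normalized Hecke operators on the left correspond to the $p_j$ acting on $\Ord_Q\pi$.

The \emph{ordinary eigenvalues} of a group at a given tame level are the mod $p$ eigenvalues of the $p_j$ on its ordinary cohomology, for all such $Q$ and all $f$. They occur already for $f=1$, because $K_L$ is pro-$p$. So they are finite in number.

The following form of the geometric lemma is due to Hauseux \cite{Ha} and Heyer \cite{He}; compare \cite[\S5.3]{ACC}. We recall the argument, since our coefficients are not a field.

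\begin{lem}\label{cells}
Let $P=MU_P$ contain the diagonal torus. Then $\Ord_Q\Ind_P^G\sigma$ has a filtration, functorial in $\sigma$, indexed by the double cosets $PwQ$. With $P^w=w^{-1}Pw$, the graded pieces are
\[
\Ind_{P^w\cap L}^L\bigl(\Ord_{M^w\cap Q}\sigma^w\otimes\delta_w\bigr)[-\dim(U_P^w\cap U_Q)].
\]
Here $\delta_w$ is the unit part of an algebraic character, so it is trivial on the $p_j$.
\end{lem}

\begin{proof}
The Bruhat filtration has graded pieces $\text{c-Ind}_{P^w\cap Q}^Q\sigma^w$. Induction from $(P^w\cap L)U_Q$ to $Q$ commutes with $\Ord_Q$ by the Iwasawa decomposition of $L$. For the remaining compact induction, Shapiro's lemma writes the $U_Q(\bZ_p)$-cohomology as a sum over $(P^w\cap U_Q)\backslash U_Q/U_Q(\bZ_p)$. Each summand is moved into the trivial one by a power of the contracting operator. So we are left with the cohomology of $(P^w\cap U_Q)(\bZ_p)$ in $\sigma^w$. The normal subgroup $(U_P^w\cap U_Q)(\bZ_p)$ acts trivially and is filtered by root groups $\bZ_p$. For each of them, the operator is divisible by $p$ on $H^0$ and bijective on $H^1$. Hence only the top cohomology of this subgroup survives.
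\end{proof}

\subsection{Lifting to characteristic zero}
Let $G=\Sp_{2g}$, $d=d_g$, and $p>2g$. Call $\fM$ \emph{good} if it satisfies the hypothesis of Theorem \ref{YZ} and its Galois representation $\rho_\fM$ is the sum of the trivial character and irreducible representations of dimension at least $3$. By Hochschild--Serre and duality, Theorem \ref{YZ} then holds for all the coefficient systems used below.

Call a weight $\lambda$ \emph{general} if its infinitesimal character $(h_1,\dots,h_g)$ satisfies $|\sum c_jh_j|>1$ for every nonzero integer vector with $|c_j|\le2$.

\begin{lem}\label{lift}
Let $\fM$ be good and $\lambda$ general. Let $\cV_\lambda$ be the local system of $V_\lambda$, twisted by a finite order character of the tame level.
\begin{enumerate}
\item The $\fM$-part of the cohomology of $\cV_\lambda$ on each boundary stratum is finite.
\item $H^{d-1}(\partial X^G_K,\cV_\lambda\otimes D)_\fM$ is a subquotient of $H^d_c(X^G_K,\cV_\lambda)_\fM[1/p]$, compatibly with all Hecke operators.
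\item The spherical Hecke algebra acts semisimply on the latter space. Each eigensystem has a Galois representation $r\colon\Gamma\to\SO_{2g+1}(\ov\bQ_p)$ with no nonzero isotropic subrepresentation.
\item If the eigenform is $Q$-ordinary, then $r|_{\Gamma_p}$ is conjugate into the dual parabolic subgroup $\wh Q$. The determinant of its $j$-th block, viewed as a character of $\bQ_p^\times$, sends $p$ to the eigenvalue of $p_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the theorems of Kostant and Franke \cite{Fr}, the cuspidal support of a rational eigenclass on a stratum includes a cusp form on some $\GL_j$ whose infinitesimal character consists of $j$ of the $h_i$, with signs. These numbers are symmetric about their mean by \cite[Lemme 4.9]{Cl}. Since $\lambda$ is general, $j\le2$. Then $\rho_\fM$ contains $\sigma\oplus\sigma^\vee$ with $\dim\sigma\le2$, which is excluded.

(2) By Theorem \ref{YZ}, the boundary group injects into $H^d_c(\cV_\lambda\otimes D)_\fM$, and $H_c^{d+1}(\cV_\lambda)_\fM=0$.

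(3) By (1), the space is interior cohomology, so it comes from the discrete spectrum. No two of $0,\pm h_j$ differ by $1$, so each Arthur parameter is a sum of self-dual cusp forms. By \cite[Theorem 2.1.1]{BLGGT}, $r$ exists and is orthogonal and pure of weight $0$, with Hodge--Tate weights $0,\pm h_j$. By purity, the weights of any subrepresentation add up to $0$. Those of an isotropic one include neither $0$ nor an opposite pair, so it is zero.

(4) Number the blocks in the order given by $Q$, and assume that $Q$ is standard. The eigenvalues of the $p_j$ determine the central character at the $p_j$ of a constituent of the Jacquet module. By \cite{Mo} and \cite{BLGGT2}, the semisimplified Weil--Deligne representation of $r|_{\Gamma_p}$ is $1\oplus\bigoplus(\phi_j\oplus\phi_j^\vee)$, with $\det\phi_j$ given by this central character. Ordinarity says that the total slope of $\phi_1\oplus\dots\oplus\phi_j$ is the sum of that many smallest Hodge--Tate weights. The weights are distinct, so weak admissibility turns this piece into a subrepresentation, as in \cite[\S3.1]{CN}. It is isotropic because its slopes have the same sign.
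\end{proof}

\begin{cor}\label{eigen}
If $\fM$ is good, each ordinary eigenvalue of $G$ at $\fM$ either occurs in the boundary or is a product of eigenvalues of an element of $\rho_\fM(\Gamma)$.
\end{cor}

\begin{proof}
Suppose it does not occur in the boundary. Then its generalized eigenspace is concentrated in degree $d$ by Theorem \ref{YZ}. By \eqref{control}, it lifts to characteristic zero in any weight, as $K_L$ acts trivially on $W/\varpi$. Apply Lemma \ref{lift}(4).
\end{proof}

\section{Preliminary analysis}

\subsection{Reductions and auxiliary choices}\label{choices}
We may assume $n\ge3$. As $\rho_\fm$ is irreducible, $\fm$ does not occur in the boundary of $X_K$; cf.\ \cite[\S4]{NT1}. So Poincar\'e duality exchanges vanishing below $b_n$ for $\fm$ with vanishing above $t_n$ for its dual. Vanishing below $b_n$ descends from deeper levels by Hochschild--Serre. Thus, if Theorem \ref{main} fails, there is a counterexample in degree $>t_n$ with trivial coefficients at every sufficiently divisible principal level $\fn$. After twisting by $\omega$ if necessary, it occurs in $X_K^{\GL_n}$, of which $X_K$ is a double cover.

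Put
\[
h=3n,\qquad m=2h,\qquad g=m+n,\qquad d=d_g,\qquad b=\lceil n/4\rceil .
\]
Choose a large prime $\ell_0$ at which $\rho_\fm$ is unramified. The elliptic curve $E\colon y^2+xy=x^3+p\ell_0$ is semistable, and its discriminant has valuation $1$ at $p$ and at $\ell_0$. So $\Gamma$ acts on $E[p]$ through all of $\GL_2(\bF_p)$ \cite{Ma}, and the inertia groups at $p$ and $\ell_0$ contain transvections. Let $\tau_0$ be $\Sym^{m-1}E[p]$ or any twist of it by a power of $\omega$. Then:
\begin{itemize}
\item $\tau_0$ has a unique $\Gamma_p$-stable full flag.
\item The kernel of $\rho_\fm\oplus\omega$ maps onto $\SL_2(\bF_p)$. In particular, $\tau_0\otimes\rho_\fm$ and $\tau_0\otimes\rho_\fm^\vee$ are irreducible.
\item For $\fn$ sufficiently divisible, $\tau_0$ occurs in degree $t_m=h^2+h-1$ in the Borel-ordinary cohomology of $\GL_m$. Indeed, $\Sym^{m-1}E$ is cuspidal \cite{NT2}, of weight zero, and Steinberg at $p$ up to an unramified twist. Since $m$ is even, it occurs with both signs at infinity.
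\end{itemize}
Fix such an $\fn$, divisible by $p\ell_0$. Let $t$ be the largest degree in which some $\rho_\fm\otimes\omega^j$ occurs for $\GL_n$ at level $\fn$. We will derive a contradiction from
\[
t_n<t<d_n .
\]

Let $G=\Sp_{2g}$. Let $P,P_1,P_2$ be the standard parabolic subgroups with Levi factors
\[
M=\GL_m\times\GL_n,\qquad \GL_m\times\Sp_{2n},\qquad \GL_g,
\]
respectively. Let $\rho_0$ be the twist of $\rho_\fm$ that is the parameter, relative to $P$, of an eigensystem occurring in degree $t$.

We now choose two Dirichlet characters, in this order.
\begin{enumerate}
\item $\eta$ has prime order $r_1$ and prime conductor $\ell_1\nmid\fn$. Here $r_1$ divides neither the order of the image of $\tau_0\oplus\rho_0\oplus\omega$ nor the order of any ordinary eigenvalue of $\GL_m$ or $\GL_n$ at level $\fn$.
\item $\psi$ has prime order $r_2\ne r_1$ and prime conductor $\ell_2\nmid\fn\ell_1$. Here $r_2$ satisfies the same conditions, and also does not divide the order of any ordinary eigenvalue of $\GL_g$ at level $\fn\ell_1$.
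\end{enumerate}
We require that $r_i>4g$, that $r_i\equiv7\bmod 8$, and that $p$ is a nonzero square modulo $r_i$. Let $S$ be the set of primes dividing $\fn\ell_1\ell_2$. By Chebotarev's theorem for Kummer extensions, we can arrange that $\eta$ and $\psi$ are both nontrivial on $\Gamma_v$ for every $v\in S$. Put
\[
\tau=\tau_0\otimes\eta\psi,\qquad \rho=\rho_0\otimes\psi,
\]
and take the finite field $k$ large enough for all that follows.

Let $\fM$ be the eigensystem of $G$ with $\rho_\fM=\tau\oplus\rho\oplus1\oplus\rho^\vee\oplus\tau^\vee$. It is good. To see this, start from a Frobenius element at which $\rho_0$ is generic. Without changing its image under $\rho_0\oplus\omega$, make $\eta$ and $\psi$ nontrivial on it, and make it act on $E[p]$ through a nonsplit torus with eigenvalue ratio of order at least $(p+1)/2>2m$. Then no root outside $\GL_n$ takes the value $\ell$. The analogous eigensystems of $\Sp_{2m}$ and $\Sp_{2n}$ are good as well.

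Let $Z\cong\mathbb G_m^2$ be the center of $\wh M\subset\SO_{2g+1}$. Its positive roots, and the actions of $\Gamma$ on the root spaces, are as follows.
\[
\begin{array}{c|cccccc}
\nu&\alpha&2\alpha&\beta&\alpha+\beta&2\alpha+\beta&\delta=2\alpha+2\beta\\ \hline
\fg_\nu&\rho&\wedge^2\rho&\tau\otimes\rho^\vee&\tau&\tau\otimes\rho&\wedge^2\tau
\end{array}
\]
Let $\ov\Gamma$ be the image of $(\tau,\rho,\omega)$. It contains the central element
\[
z=(\eta\psi(\Frob_p),\psi(\Frob_p))\in Z(k),
\]
and so does the image of $\Gamma_v$ for each $v\in S$. The orders of $\beta(z)$ and $\alpha(z)$ are $r_1$ and $r_2$. Since $p$ and $2$ are squares modulo $r_i$ and $-1$ is not,
\begin{equation}\label{z}
\nu(z)^{p^j}\nu'(z)\ne1\qquad\text{for $j\ge0$, $\nu$ a positive root, and $\nu'$ a positive root or $0$.}
\end{equation}

\subsection{Two orderings}\label{orderings}
Let $L=\GL_1^m\times\GL_n\subset M$. Take real numbers $v_1>\dots>v_m$ and $u$ with distinct nonzero absolute values. The vector $(v_1,\dots,v_m,u,\dots,u)$ defines a parabolic subgroup $Q\subset G$ with Levi factor $L$. Choose a basis $e_1,\dots,e_m$ of $\tau$ consisting of weight vectors for $\SL_2$ and adapted to the $\Gamma_p$-stable flag. Then $\fg_\nu^+\coloneqq\fg_\nu\cap\Lie\wh Q$ is $\Gamma_p$-stable. The space $\fg_\delta^+$ is spanned by the $e_j\wedge e_{j'}$ with $(j,j')$ in
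\[
\cD=\{(j,j'): j<j',\ v_j+v_{j'}>0\}.
\]
Every subset of $\{(j,j'):j\le j'\}$ that is closed under decreasing the indices has the form $\{v_j+v_{j'}>0\}$ for suitable $v_j$.

Let $\cD_0=\{j<j',\ j+j'\le m\}$, a set with $h(h-1)$ elements, and put
\[
\Delta_1=(2n+1)b+t-1,\qquad \Delta_2=nb+t-d_n.
\]
Using $n/4\le b\le n/2$ and $d_n-b_n\le t<d_n$, we find
\begin{equation}\label{size}
0\le\Delta_2\le\Delta_1,\qquad b^2+\Delta_1\le\tfrac74n^2+n\le\tbinom{h-b}{2}.
\end{equation}
To define $\cD_1$, add to $\cD_0$ all pairs with $j'\le h+b$. To define $\cD_2$, add only those which also have $j\le h$. In either case, at most $b^2$ pairs are new. Then remove pairs, in decreasing lexicographic order of $(j',j)$, until
\[
|\cD_i|=h(h-1)-\Delta_i.
\]
By \eqref{size}, only pairs with $j'>h+b$ are removed. We use the following two orderings.
\begin{enumerate}
\item $Q_1$: take $\cD=\cD_1$ and $v_{h+b}>u>0>-u>v_{h+b+1}$.
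\item $Q_2$: take $\cD=\cD_2$, with $v_h>-u>0>v_{h+1}$ and $v_{h+b}>u>v_{h+b+1}$.
\end{enumerate}
Note that $Q_1\cap\GL_g=Q_2\cap\GL_g$. The dimensions are as follows.
\[
\begin{array}{c|cccccc}
\nu&\alpha&2\alpha&\beta&\alpha+\beta&2\alpha+\beta&\delta\\ \hline
\fg_\nu^+\text{ for }Q_1&n&\binom n2&n(h+b)&h+b&n(h+b)&h(h-1)-\Delta_1\\
\fg_\nu^+\text{ for }Q_2&0&0&n(h+b)&h&nh&h(h-1)-\Delta_2\\
\fg_\nu^{c=1}&&&nh&h&nh&h(h-1)
\end{array}
\]
Summing the first two rows, we see that $s_i\coloneqq\dim(U_P\cap U_{Q_i})$ satisfies
\begin{equation}\label{degree}
s_1+t_m+t=d,\qquad s_2+t_m+t=d-1 .
\end{equation}

For a Galois module $W$ with a $\Gamma_p$-stable subspace $W^+$, put
\[
e(W)=\dim W^+-\dim W^{c=1}.
\]
Let $\wh U$ be the unipotent radical of $\wh P$, and let $n^\pm$ be the multiplicity of $\pm1$ in $\rho(c)$. Since $n^-(n^++1)\le t_n+1\le t$, the ordering $Q_1$ gives
\begin{equation}\label{euler}
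e(\Lie\wh U)=n^-(n^++1)+(2n+1)b-\Delta_1\le1 .
\end{equation}

\subsection{A group-theoretic result}
As $p>2m$, the restriction of $\wedge^2\tau$ to $\SL_2(\bF_p)$ is the sum of the $h$ distinct irreducible representations $\Sym^{4j}$, $0\le j<h$.

\begin{lem}\label{wedge}
Suppose that $\cD$ is $\cD_1$, $\cD_2$, or a subset of $\cD_0$. Then every $\Gamma$-submodule $W\subset\wedge^2\tau$, with $W^+=W\cap\fg_\delta^+$, satisfies $e(W)\le0$.
\end{lem}

\begin{proof}
Give $e_j\wedge e_{j'}$ the weight $w=m+1-j-j'$. Both $W$ and $F\coloneqq\fg_\delta^+$ are graded. The summand $\Sym^{4j}$ has $2j$ positive weights. It is twisted by an odd character, so its $c$-invariants also have dimension $2j$. We must therefore prove that $\dim(W\cap F)\le\dim W_{>0}$. This is clear if $W_w\cap F_w=0$ for all $w\le0$, and in particular if $\cD\subset\cD_0$.

Order the basis of the weight $w$ space by $j'$. This space has dimension $h-\lceil|w|/2\rceil$. The Casimir operator preserves $W_w$, and its matrix is tridiagonal with nonzero entries next to the diagonal. Let $F'$ be the span of an initial segment of the basis. Applying the operator repeatedly to a nonzero vector of $W_w\cap F'$, we see that
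\begin{equation}\label{transverse}
W_w\cap F'=0\quad\text{or}\quad W_w+F'\text{ is the whole weight space.}
\end{equation}

Suppose that $W_w\cap F_w\ne0$ for some $w\le0$. Then $F_w$ lies in the span $F'$ of the pairs with $j'\le h+b$, which has codimension $h-b$. By \eqref{transverse}, $\dim W_w>h-b$. So $W$ omits fewer than $b$ of the summands.

Now let $w>0$. Then $F_w$ is the span of an initial segment. Its codimension $c_w$ is the number of removed pairs of weight $w$, so $c_w\le\max(0,h-b-w)\le\dim W_w$. By \eqref{transverse}, $\dim(W_w\cap F_w)=\dim W_w-c_w$. The weights $w\le0$ contribute at most the number of added pairs. Hence $\dim(W\cap F)\le\dim W_{>0}-\Delta_i$.
\end{proof}

\section{Galois-theoretic results}\label{galois}

\subsection{Twists}
Fix a nonprincipal ultrafilter on the positive integers $N$; ``for most $N$'' refers to it. A \emph{twist} is a sequence of homomorphisms $a_N\colon\Gamma\to X_*(Z)/p^N$, unramified outside sets $\Sigma_N$ of primes of a fixed cardinality. We require that each $\ell\in\Sigma_N$ lies outside $S$, is $1$ modulo $p^N$, and has Frobenius $z$ in $\ov\Gamma$.

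Let $\Pi_N$ be the largest quotient of $\Gamma$ that is unramified outside $S\cup\Sigma_N$ and is an extension of $\ov\Gamma$ by a pro-$p$ group. By class field theory, its number of generators is bounded. Write $\Pi_N=\mathcal F/R_N$ for a fixed finitely generated free profinite group $\mathcal F$. For an open normal subgroup $O\subset\mathcal F$, the group $OR_N$ is the same for most $N$. Let $\Pi$ be the inverse limit of the resulting quotients $\mathcal F/OR_N$.

The group $\Pi$ is a quotient of the ultraproduct of the $\Pi_N$. It receives maps from the $\Gamma_v$ for $v\in S\cup\{\infty\}$. The twist gives $a\colon\Pi\to X_*(Z)\otimes\bZ_p$, and hence a character
\[
\chi=(1+T)^a\colon\Pi\to Z(k[[T]]).
\]
Let $\ov\kappa$ be an algebraic closure of $k((T))$.

For a finite $\Pi$-module of $p$-power order, $H^1(\Pi,-)=H^1(\Pi_N,-)$ for most $N$. So the Greenberg--Wiles formula for Selmer groups holds for $\Pi$, where conditions at $\Sigma_N$ are imposed for most $N$. Applying it to a lattice modulo $T^j$ and letting $j\to\infty$, we obtain it for representations over finite extensions of $k((T))$.

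Fix $\gamma_0\in\Gamma_p$ lifting $z$ and generating a pro-$\{r_1,r_2\}$ group. Its order in $\Pi_N$ is $r_1r_2$. Suppose that $\gamma_0$ fixes no nonzero vector of a $\Pi$-module $W$. Each local group at $S\cup\Sigma_N$ contains a lift of $z$. By local duality, $W$ then has no local $H^0$ or $H^2$ at these places, and no local $H^1$ except at $p$.

Given a $\Gamma_p$-stable subspace $W^+$ of such a module, let $H^1_f(W)$ be the group of classes that come from $W^+$ at $p$. It equals the space of cocycles $\xi$ with $\xi(\gamma_0)=0$ and $\xi(\Gamma_p)\subset W^+$. In particular, it vanishes if it does so for the graded pieces of a filtration, with the induced subspaces. The dual Selmer group is $H^1_f(W^D)$, where $W^D=W^\vee(1)$ carries the subspace $(W^+)^\perp$. We have $e(W^D)=-e(W)$.

\subsection{Selmer schemes}
We consider a unipotent group $U$ over $k$ with commuting actions of $\ov\Gamma$ and $Z$, a subgroup $U^+$, and an open condition on cocycles $\xi$ with values in $U$. There are two situations.
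\begin{enumerate}
\item[(A)] $U=W$ is a $k[\ov\Gamma]$-module on which $z$ acts by $\nu(z)$ for a root $\nu$. The torus $Z$ acts through $\nu$, and $U^+=W^+$. The condition is $\xi\ne0$. Put $\varrho=1$.
\item[(B)] $U=\wh U$ and $U^+=\wh U\cap\wh Q_1$. Write $\log\xi=\sum_\nu x_\nu$. The condition is that $x_\beta\ne0$ and $x_\nu\ne0$ for some $\nu\ne\beta$. Put $\varrho=2$.
\end{enumerate}
Let $\Pi$ act on $U$ through $\ov\Gamma$ and $\chi$. Consider the continuous cocycles $\xi\colon\Pi\to U$ with $\xi(\gamma_0)=1$ and $\xi(\Gamma_p)\subset U^+$. They are parametrized by a $Z$-stable closed subscheme $\cS\subset U^j$ over $k[[T]]$, where $j$ is the rank of $\mathcal F$. Indeed, the weight spaces of the coordinate ring of $U^j$ are finite over $k[[T]]$. So the universal cocycle extends continuously to $\mathcal F$, and our conditions generate a homogeneous ideal.

Let $\cX\subset\cS$ be the open subscheme defined by the condition in (A) or (B). The $Z$-orbits in $\cX$ have dimension $\varrho$. The quotient $\cX/Z$ is projective over $k[[T]]$: it is closed in a projective space in (A), and in a weighted projective bundle over a projective space in (B). The same constructions apply to twists with several parameters.

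Let $\fz=\Lie Z$, $\fu=\Lie U$, $\fb=\fz\oplus\fu$, and $\fb^+=\fz\oplus\fu^+$. A point $\xi\in\cS(\ov\kappa)$ makes $\fb$ a $\Pi$-module, with $\gamma$ acting by $\Ad\xi(\gamma)\circ\gamma$. Let $W_\xi$ be the quotient of $\fb$ by the submodule generated by $\fz$, and let $W_\xi^+$ be the image of $\fb^+$. This is the largest quotient of $\fb$ without $\gamma_0$-invariants.

\begin{lem}\label{kill}
Suppose that $e(\fu)<\varrho$ and that $H^1_f(W_\xi^D)=0$ for all $\xi\in\cX(\ov\kappa)$. Then there is another twist for which $\cX(\ov\kappa)$ is empty. Moreover, any finitely many sets of the form $\cX(\ov\kappa)$ that are already empty can be kept empty.
\end{lem}

\begin{proof}
\emph{Step 1: tangent spaces.} Add $q$ further sequences of primes to the $\Sigma_N$. Each gives characters $\Gamma\to\bZ/p^N$ of prime conductor. Using them, we deform $\chi$ to a character with values in $Z(k[[T,T_1,\dots,T_{2q}]])$. Let $\cX'$ be the corresponding scheme. Its fiber at $T_1=\dots=T_{2q}=0$ has the same $\ov\kappa$-points as $\cX$. Indeed, Frobenius at a new prime has no nontrivial fixed point on $U$, so cocycles are unramified there.

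Fix $\xi\in\cX(\ov\kappa)$, and let $\mathcal T_\xi$ be the tangent space at $\xi$ of $\cX'$ over $k[[T]]$. A tangent vector is a cocycle with values in $\fb$ that vanishes at $\gamma_0$, sends $\Gamma_p$ into $\fb^+$, and has $\fz$-component unramified outside the new primes.

Let $\mathcal L$ be the corresponding local conditions on $H^1(\fb)$. The terms $\dim\mathcal L_v-\dim H^0(\Gamma_v,\fb)$ are $\dim\fu^+$ at $p$, $2$ at a new prime, $-2-\dim\fu^{c=1}$ at infinity, and $0$ elsewhere. The kernel of $\mathcal T_\xi\to H^1_{\mathcal L}(\fb)$ consists of the coboundaries of elements of $\fz$, so it has dimension $2-\dim H^0(\fb)$. With $Y=\fb^\vee(1)$, we have $H^0(Y)=0$. The Greenberg--Wiles formula gives
\begin{equation}\label{tangent}
\dim\mathcal T_\xi\le2q+e(\fu)+\dim H^1_{\mathcal L^\perp}(Y).
\end{equation}

\emph{Step 2: detecting dual classes.} Take $q=0$, and let $y$ be a cocycle representing a nonzero class in $H^1_{\mathcal L^\perp}(Y)$. Normalize it by $y(\gamma_0)=0$. Let $\langle\gamma_0\rangle\ltimes H$ be the closed normal subgroup of $\Pi$ generated by $\gamma_0$, with $H$ pro-$p$. Then $\xi|_H$ is a homomorphism to $U$. Its kernel $H'$ is normal in $\Pi$ and acts trivially on $Y$. We claim that $y(H')$ contains a nonzero $\gamma_0$-invariant vector.

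Suppose not. The additive group $y(H')$ is $\Pi$-stable, so it is stable under averaging over $\langle\gamma_0\rangle$. Its span is therefore a submodule without $\gamma_0$-invariants, and lies in $Y_0\coloneqq W_\xi^D$. Hence $y\bmod Y_0$ descends from $H$ to $\xi(H)$.

Filter $Y/Y_0$ by the weights of $Z$, so that $\xi(H)$ acts trivially on the graded pieces. If $y\bmod Y_0$ were nonzero on $H$, its leading term would be a nonzero $z$-equivariant homomorphism from $\xi(H)$ to a graded piece. But $\xi(H)$ is filtered by $\bF_p[z]$-submodules of the weight spaces of $\fu$, while the weights of $Y$ are zero or of the opposite sign. This contradicts \eqref{z}.

Thus $y\bmod Y_0$ vanishes on the normal subgroup $\langle\gamma_0\rangle\ltimes H$, and so it takes $\gamma_0$-invariant values. In other words, $y$ takes values in $\fz^\vee(1)\oplus Y_0$. The map $\fb\to\fz\oplus W_\xi$ is surjective on local conditions, since the local $H^2$ of the kernels vanish. So the two components of $y$ lie in the respective dual Selmer groups. The first of these groups is zero because $\bZ^\times$ and the class group of $\bQ$ have order prime to $p$. The second is zero by assumption. This contradiction proves the claim.

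Choose $\gamma\in H'$ with $y(\gamma)$ nonzero and $\gamma_0$-invariant. Then $y(\gamma\gamma_0)\notin(\gamma\gamma_0-1)Y$. The element $\gamma\gamma_0$ lifts $z$ and has trivial $p$-adic cyclotomic character. By Chebotarev, it is the limit of the Frobenius elements of an allowed sequence of primes. Adding this sequence removes $y$ from the dual Selmer group. After finitely many such steps, that group is zero.

\emph{Step 3: conclusion.} The function $\dim\mathcal T_\xi-2q$ is upper semicontinuous in $\xi$, and it does not increase when primes are added. By Step 2 and noetherianity, one finite set of new sequences gives
\[
\dim\mathcal T_\xi\le2q+e(\fu)<2q+\varrho\qquad\text{for all }\xi\in\cX(\ov\kappa).
\]
Base change $\cX'$ to $\ov\kappa[[T_1,\dots,T_{2q}]]$. A dominant irreducible component would be $Z$-stable, so it would meet the closed fiber by properness. At a closed point of that fiber, its dimension would be at least $2q+\varrho$. This is impossible.

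So the image of $\cX'$ lies in the zero locus of a nonzero element of $k[[T,T_1,\dots,T_{2q}]]$. By properness, the same holds for each of the schemes that already had no $\ov\kappa$-points. The product of these power series stays nonzero under the substitution $1+T_j=(1+T)^{p^{f_j}}$ for $0\ll f_1\ll\dots\ll f_{2q}$. This substitution defines the required twist.
\end{proof}

\begin{prop}\label{twist}
There is a twist with the following properties.
\begin{enumerate}
\item For $Q_1$, we have $H^1_f(\fg_\nu)=0$ for $\nu=\delta$ and for all negative $\nu\ne-\delta$. Moreover, $\cX(\ov\kappa)$ is empty in situation \textup{(B)}.
\item For $Q_2$, we have $H^1_f(\fg_\nu)=0$ for all positive $\nu\ne\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
We start from the trivial twist and apply Lemma \ref{kill} repeatedly.

In situation (A), $W_\xi$ is the quotient of $W$ by the span of the values of $\xi$. It is zero if $W$ is absolutely irreducible. So we can achieve $H^1_f(W)=0$ for any such $W$ with $e(W)\le0$. By Lemma \ref{wedge}, we can also achieve it for all submodules of $\fg_\delta$, in increasing order: once the proper submodules of $W$ are done, $W_\xi=0$ again.

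Each of the other root spaces in the statement is either irreducible with $e\le0$, or has $\fg_\nu^+=0$. In the latter case, we treat its composition factors. This gives all the assertions about $H^1_f$. For $Q_1$, we achieve in the same way $H^1_f(W^D)=0$ for all composition factors $W$ of the $\fg_\nu$ with $\nu$ positive and $\nu\ne\delta$, because they have $e(W)\ge0$.

It remains to apply Lemma \ref{kill} in situation (B). The numerical hypothesis is \eqref{euler}. For the other hypothesis, it is enough to show that $\fg_\delta$ lies in the submodule $\fb'$ generated by $\fz$.

Since $z$ separates the roots, $\fb'$ is graded. Looking at leading terms, we see that it is stable under $\ov\Gamma$. It is then stable under each $\Ad\xi(\gamma)$, and so under brackets with each $x_\nu(\gamma)$. Thus $\fb'$ contains the Lie algebra generated by the $\ov\Gamma$-translates of the $x_\nu(\gamma)$.

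This Lie algebra contains the irreducible module $\fg_\beta$. Also, $x_\nu\ne0$ for some $\nu\ne\beta,\delta$, since otherwise $x_\delta$ would be a nonzero element of $H^1_f(\fg_\delta)$. Bracketing with $\fg_\beta$ if $\nu$ is $\alpha$ or $2\alpha$, we see that the Lie algebra contains one of the irreducible modules $\fg_{\alpha+\beta}$ and $\fg_{2\alpha+\beta}$. Finally,
\[
[\fg_{\alpha+\beta},\fg_{\alpha+\beta}]=[\fg_\beta,\fg_{2\alpha+\beta}]=\fg_\delta. \qedhere
\]
\end{proof}

\subsection{Absence of congruences}
Fix a twist as in Proposition \ref{twist}. Let $\zeta_N$ be a primitive $p^N$-th root of unity and put $\chi_N=\zeta_N^{a_N}$. Then $\rho_\fM\chi_N$ is a representation over $\ov\bZ_p/p$.

We say that a system of eigenvalues of the $p_j$ for $L$ has \emph{type $z$} if the $\{r_1,r_2\}$-primary parts of their reductions are $\eta\psi(\Frob_p)$ for the blocks $\GL_1$ and $\psi(\Frob_p)^n$ for the block $\GL_n$.

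\begin{prop}\label{nocong}
Let $i\in\{1,2\}$ and let $0<\epsilon\le1$ be rational. For most $N$, there is no representation $r_N$ as in Lemma \ref{lift}(3),(4) that is unramified outside $S\cup\Sigma_N$, is $Q_i$-ordinary of type $z$, and has the same characteristic polynomials as $\rho_\fM\chi_N$ modulo $p^\epsilon$.
\end{prop}

\begin{proof}
Suppose that $r_N$ exists for most $N$. It factors through $\Pi_N$ and preserves a self-dual $\ov\bZ_p$-lattice. The lattice and the ordinary flag decompose under $\gamma_0$, whose eigenvalues are the Teichm\"uller lifts of those of $z$. The type determines the eigenspace in which each graded piece of the flag lies. So we may assume that $r_N$ is integral, that $r_N(\gamma_0)$ is the Teichm\"uller lift of $z$, and that $r_N(\Gamma_p)\subset\wh Q_i$.

Let $A$ be the ultrapower of $\ov\bZ_p$ with $T=(\zeta_N-1)_N$ inverted. It is a valuation ring with divisible value group $\Lambda$, and its maximal ideal contains $p^\epsilon$. Its residue field $\kappa$ is a complete valued extension of $k((T))$. Let $r$ be the ultraproduct of the $r_N$.

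For a root $\nu$, let $\mu_\nu\in\Lambda\cup\{\infty\}$ be the least valuation of a matrix entry of $r$ of weight $\nu$. The minimum exists because it exists for each $N$. Put
\[
\Omega=\{x\in X_*(Z)\otimes\Lambda:\ \nu(x)\le\mu_\nu\text{ for all }\nu\}.
\]
This set contains $0$. It is bounded, since $r_N$ lies in no proper parabolic subgroup. For $x\in\Omega$, conjugate $r$ by an element of $Z$ of valuation $-x$, and reduce to get a representation $r_x$ over $\kappa$. Its entries of weight $\nu$ are not all zero exactly when $\nu(x)=\mu_\nu$. We then call $\nu$ \emph{active} at $x$.

The semisimplification of $r_x$ is $\rho_\fM\chi$, and $\gamma_0$ acts on its five constituents by distinct scalars. Hence $r_x$ is block triangular for some numbering $f$ of the five weights of $Z$ on $\kappa^{2g+1}$. By orthogonality, the odd function $\mu\mapsto f(-\mu)-f(\mu)$ extends to a linear form that has the same nonzero sign on all active roots. In particular, $\Omega$ has nonempty interior. So it is a polygon, and the usual facts about edges and vertices hold over the divisible ordered group $\Lambda$.

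After conjugating by $\wh M(\kappa)$, we can write $r_x=\xi\cdot\rho_\fM\chi$. Here $\xi$ is a cocycle with values in the unipotent group generated by the active roots. We have $\xi(\gamma_0)=1$. We still have $\xi(\Gamma_p)\subset\wh Q_i$, because $\tau$ has only one $\Gamma_p$-stable flag.

The cocycle $\xi$ is continuous on $\Pi$. Indeed, after rescaling by $Z(\kappa)$, we may assume that it is integral. Modulo $T^j$, the representation $r_x$ then comes from representations of the $\Pi_N$. Their images are extensions of a group of bounded order by a boundedly generated nilpotent group of exponent $p$ and class at most $4$. So these images have bounded order.

At a point in the interior of an edge, the active roots are positive multiples of the outer normal. If $\nu$ is the shortest one, the $\nu$-component of $\xi$ shows that $H^1_f(\fg_\nu)\ne0$.

If $i=2$, every outer normal therefore has nonpositive $\alpha$-coefficient. This contradicts the boundedness of $\Omega$.

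If $i=1$, every outer normal is proportional to a positive root or to $-\delta$, with a positive factor. Among these, only $\beta$ is negative under the form $\alpha\mapsto1$, $\beta\mapsto-1$. So $\beta$ is an outer normal. One of the two adjacent edges has a normal with positive $\alpha$-coefficient. At the common vertex, all active roots are positive, and they include $\beta$ and another root. This gives a $\kappa$-point of $\cX$ in situation (B), contradicting Proposition \ref{twist}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Levels}\label{levels}
Take $\cO=W(k)[\zeta_N]$. By class field theory, we view $(\eta\psi,\psi)\chi_N$ as a character of $M(\bA)$. Define a tame level $K^p\subset G(\bA_f^p)$ as follows. It is principal of level $\fn$ at the primes $v\ne p$ dividing $\fn$. It is the parahoric subgroup of type $P_1$ at $\ell_1$, of type $P_2$ at $\ell_2$, and of type $P$ at $\Sigma_N$. It is hyperspecial elsewhere. The character above induces a character of these parahoric subgroups. Let $\theta$ be its inverse.

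Let $K_L\subset L(\bZ_p)$ be principal of level $\fn$. Choose general weights $\lambda_1,\lambda_2$ whose associated representations $W_1,W_2$ of $L$ have the same restriction to $\SL_n$, independent of $N$. For one of our complexes $\pi$, let $\Phi_i(\pi)$ be the direct summand of
\[
R\Gamma(K^pK_L,\Ord_{Q_i}\pi\otimes W_i\otimes\theta)
\]
cut out by three conditions:
\begin{itemize}
\item The Hecke algebra outside $S\cup\Sigma_N$ acts residually through $\fM$.
\item The eigenvalues of the $p_j$ have type $z$.
\item For $\ell\in\Sigma_N$, the commuting operators $[K_\ell xK_\ell]$, for $x\in M(\bQ_\ell)$ positive, act residually through the Satake parameter $z$ of $M$.
\end{itemize}
For a parabolic subgroup $P'\supset M$, let $\Phi_i(P')$ be the summand of $\Phi_i(\cC(P'))$ on which the parameter of the Levi factor is the one induced from $(\tau,\rho)$. We also write $\Phi_i(\partial)=\Phi_i(\cC(\partial))$.

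\begin{lem}\label{away}
\begin{enumerate}
\item Modulo $\varpi$, the condition at $\ell\in\Sigma_N$ gives the same cohomology as hyperspecial level localized at $z$. If $P'\supset P$, evaluation at $1\in G(\bQ_\ell)$ identifies the condition in $\Phi_i(P')$ with the analogous condition for the Levi factor.
\item At $\ell_1$ and $\ell_2$, only the trivial double coset in $P'(\bQ_\ell)\backslash G(\bQ_\ell)/K_\ell$ contributes to $\Phi_i(P')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\ell\equiv1\bmod p$, the Iwahori--Hecke algebra over $k$ is the group algebra of the affine Weyl group. The finite Weyl group has order prime to $p$, and the stabilizer of $z$ in it is the Weyl group $W_M$ of $M$. Let $H$ be the cohomology at Iwahori level, and let $H_z$ be its generalized eigenspace for the translations. The part of $H$ supported on the orbit of $z$ is induced from $H_z$. So both spaces in the first assertion equal $H_z^{W_M}$.

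For a representation induced from $P'$, the module $H$ is induced from the corresponding module for the Levi factor. So $H_z^{W_M}$ is the sum of the hyperspecial cohomology groups of the Levi factor at the Satake parameters conjugate to $z$ in $\wh G$. Evaluation at $1$ is the projection onto the term $z$. The other terms vanish, because the Satake parameter is the image of $\Frob_\ell$ under the global parameter. The assertion over $\cO$ follows from the one modulo $\varpi$.

(2) Consider the $\bZ_\ell$-points of the split center of the Levi factor. They act on the coefficients of the $w$-th summand through the $w$-conjugate of $\theta$. They act on the cohomology, residually, through the determinants of the parameter. So $\theta$ and its $w$-conjugate agree on this group. Here $\theta^{-1}$ is $\eta\circ\det_{\GL_m}$ or $\psi\circ\det_{\GL_g}$, and $r_1,r_2>4g$. This forces $w$ to lie in the trivial double coset.
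\end{proof}

\begin{lem}\label{contra}
For most $N$, the following holds for all choices of $\lambda_1,\lambda_2$. No extension of a subquotient of $H^{d-1}\Phi_2(\partial)$ by a subquotient of $H^{d-1}\Phi_1(\partial)$ has a quotient $\cO/p$ on which the Hecke algebra acts through $\rho_\fM\chi_N$.
\end{lem}

\begin{proof}
By Lemma \ref{lift}(2) and \eqref{control}, $H^{d-1}\Phi_i(\partial)$ is a subquotient of a space spanned by $Q_i$-ordinary eigenforms of type $z$. The dimension of this space is at most that of the corresponding $H^d_c$ modulo $\varpi$. By Lemma \ref{away}(1), and since $W_i/\varpi$ is a trivial module of fixed dimension, it is bounded by a constant $B$ independent of $N$ and $\lambda_i$.

Suppose that such a quotient exists. For each of the at most $2B$ eigenforms $f$, choose any Hecke operator $T_f$. After extending scalars, $\prod_f(T_f-f(T_f))$ kills the extension, so it acts as zero on the quotient. Hence some $f$ is congruent to $\rho_\fM\chi_N$ modulo $p^{1/(2B)}$. This contradicts Proposition \ref{nocong}.
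\end{proof}

\subsection{The boundary}\label{boundary}
Since $\rho_\fM$ has five distinct irreducible constituents, only strata of corank one or two survive localization at $\fM$. Decomposing them by parameters gives an exact triangle
\begin{equation}\label{octagon}
\Phi_i(\partial)\to\bigoplus_{P'}\Phi_i(P')\to\bigoplus_{P''}\Phi_i(P'').
\end{equation}
Here $P'$ runs over the eight maximal parabolic subgroups containing $M$, and $P''$ runs over the eight parabolic subgroups with Levi factor $M$. The maps are the restrictions for $P''\subset P'$, with signs. The group $P$ is contained only in $P_1$ and $P_2$. Each $P_j$ contains exactly one further $P''$, which we call $P^{(j)}$.

\begin{lem}\label{identity}
For every proper parabolic subgroup $P'\supset M$, only the double coset $P'Q_i$ in Lemma \ref{cells} contributes to $\Phi_i(P')$, provided that $P'$ is $P_1$, $P_2$, or has Levi factor $M$.
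\end{lem}

\begin{proof}
We work modulo $\varpi$ and use Lemma \ref{away} to remove $\Sigma_N$ from the level. A double coset distributes the coordinates of each block of $L$ among the factors of the Levi subgroup, with signs for the linear factors. The eigenvalue of $p_j$ is the corresponding product of ordinary eigenvalues of these factors and their inverses.

Take $P'=P_2$. After untwisting by $\psi$, Lemma \ref{away}(2) puts us at level $\fn\ell_1$ on $\GL_g$. By the choice of $r_2$, a block with $j^+$ positive and $j^-$ negative signs has an eigenvalue with $r_2$-part $\psi(\Frob_p)^{j^+-j^-}$. Type $z$ forces all signs to be positive.

Take $P'$ with Levi factor $M$. After untwisting, we are at level $\fn$ on both factors. The $r_1$-parts force every block $\GL_1$ to go to $\GL_m$ with positive sign. The $r_2$-part then forces the block $\GL_n$ to go to $\GL_n$ with positive signs.

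Take $P'=P_1$. The ordinary eigenvalues of $\Sp_{2n}$ at $\rho\oplus1\oplus\rho^\vee$ have order prime to $r_1$. For those on the boundary, this follows from Lemmas \ref{cells} and \ref{away}(2) as above. For the others, it follows from Corollary \ref{eigen}. So again every block $\GL_1$ goes to $\GL_m$ with positive sign, and this determines the double coset.
\end{proof}

Consequently, $\Phi_i(P)$ is a nonzero finite direct sum of copies of
\begin{equation}\label{chamber}
R\Gamma(X^{\GL_m}\times X^{\GL_n},W_i'\otimes D)^{\mathrm{ord}}_{(\tau_0,\rho_0)}[-s_i],
\end{equation}
with the Hecke action twisted by $(\eta\psi,\psi)\chi_N$. Here the level is $\fn$, the ordinary part is taken for the Borel subgroup of $\GL_m$ only, and $W_i'$ is $W_i$ twisted by the character of Lemma \ref{cells}. Modulo $\varpi$, the same description holds for every $P''$, with the shift $\dim(U_{P''}\cap U_{Q_i})$ and up to twists by powers of $\omega$.

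By Lemma \ref{lift}(1), the complex \eqref{chamber} has finite cohomology. If its top degree modulo $\varpi$ is $j$, then its $H^{j-1}$ is the nonzero group $H^j$ with coefficients in $\cO$. That group is obtained by base change from $W(k)$. Hence:
\begin{equation}\label{quotient}
\text{$H^{j-1}\Phi_i(P)$ has a quotient $\cO/p$ with eigensystem $\rho_\fM\chi_N$.}
\end{equation}

\begin{lem}\label{tau}
For every choice of $\tau_0$, the top degree in which $\tau_0$ occurs in the mod $p$ Borel-ordinary cohomology of $\GL_m$ at level $\fn$ is $t_m$.
\end{lem}

\begin{proof}
Suppose that the top degree is $t'>t_m$. We repeat the preceding constructions with $\rho$ deleted, so that $G=\Sp_{2m}$, $M=\GL_m$, and $Z=\mathbb G_m$. We have $0\le d_m-t'\le h^2$. Choose an ordering for which $\{j\le j':v_j+v_{j'}>0\}$ has $d_m-t'$ elements and lies in $\{j+j'\le m\}$.

Then $e(\tau)\le0$ and $\cD\subset\cD_0$. Lemmas \ref{wedge} and \ref{kill} give a twist with $H^1_f(\tau)=H^1_f(\wedge^2\tau)=0$. Proposition \ref{nocong} holds for this twist: $\Omega$ is now a bounded interval, and one of its endpoints would give a nonzero class in one of these two groups. So Lemma \ref{contra} holds too, with a single ordering.

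The boundary has only strata of corank one, so $\Phi(P)$ is a direct summand of $\Phi(\partial)$. Its top degree modulo $\varpi$ is $d_m$. Thus \eqref{quotient} contradicts Lemma \ref{contra}.
\end{proof}

We return to $G=\Sp_{2g}$. By \eqref{degree} and Lemma \ref{tau}, the top degrees of $\Phi_1(P)$ and $\Phi_2(P)$ modulo $\varpi$ are $d$ and $d-1$. Put
\[
H_1=H^{d-1}\Phi_1(P),\qquad H_2=H^{d-2}\Phi_2(P).
\]
Let $I_i\subset H_i$ be the image of the cohomology of $\Phi_i(P_2)$. We have no direct control of $I_i$, since it depends on the torsion Eisenstein cohomology of $\GL_g$. This is why two orderings are needed.

By Lemmas \ref{away} and \ref{identity} and the K\"unneth formula, the restriction maps out of $\Phi_i(P_1)$ are the boundary restriction maps of $\Sp_{2n}$, tensored with the ordinary complex of $\GL_m$ and shifted. The shift is $s_1-d_n$ for $i=1$, and $s_2$ for $i=2$.

\subsection{The ordering (1)}

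\begin{lem}\label{one}
$I_1$ is a subquotient of $H^{d-1}\Phi_1(\partial)$.
\end{lem}

\begin{proof}
The fiber of $\Phi_1(P_1)\to\Phi_1(P)\oplus\Phi_1(P^{(1)})$ is given by the compactly supported cohomology of $\Sp_{2n}$. By Theorem \ref{YZ} and Lemma \ref{tau}, it lies in degrees at most
\[
(s_1-d_n)+t_m+d_n=d-t<d.
\]
So any $x\in H_1$ lifts to a class $x_1$ on $\Phi_1(P_1)$ that restricts to zero on $\Phi_1(P^{(1)})$.

If $x\in I_1$, it also lifts to a class $x_2$ on $\Phi_1(P_2)$. Passing from $P$ to $P^{(2)}$ replaces $\beta$ by $-\beta$, which lowers the shift by $2nb$. So $H^{d-1}\Phi_1(P^{(2)})=0$, by Lemma \ref{tau} and the maximality of $t$. By \eqref{octagon}, the pair $(x_1,x_2)$, extended by zero, comes from $H^{d-1}\Phi_1(\partial)$. Its restriction to $\Phi_1(P)$ is $x$.
\end{proof}

\subsection{The ordering (2)}

\begin{lem}\label{two}
$H_2/I_2$ is a subquotient of $H^{d-1}\Phi_2(\partial)$.
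\end{lem}

\begin{proof}
The map $\Phi_2(P_1)\to\Phi_2(P)$ is induced by a map $C\to C'$ of perfect complexes over $\cO$. Here $C$ is a summand of the cohomology of $\Sp_{2n}$. By Theorem \ref{YZ}, it is represented by free modules in degrees $\ge d_n$. The complex $C'$ computes the cohomology of $\GL_n$, with no shift because $u<0$. So it is represented by free modules in degrees $\le t<d_n$. Hence the map is zero.

It follows that the cokernel of the second map in \eqref{octagon}, in degree $d-2$, surjects onto $H_2/I_2$. This cokernel injects into $H^{d-1}\Phi_2(\partial)$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Fix $\lambda_1$, and fix an $N$ for which Lemma \ref{contra} holds. Write $\cC(P)$ as induced from $P_2$, and apply Lemmas \ref{cells} and \ref{identity}. This identifies the map $\Phi_i(P_2)\to\Phi_i(P)$, up to shift, with a boundary restriction map on the ordinary cohomology of $\GL_g$. Since $Q_1\cap\GL_g=Q_2\cap\GL_g$, the two maps differ only in their coefficients, by an algebraic character of $K_L$.

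Choose $f$ such that $p^f$ kills the cohomology of $\Phi_1(P_2)$ and $\Phi_1(P)$, using Lemma \ref{lift}(1). We are free to twist $W_2$ by any character of $L$ lying deep in an open cone and away from finitely many hyperplanes. So we can choose a general $\lambda_2$ for which the two coefficient systems agree modulo $p^{2f+1}$.

For a perfect complex $C$ over $\cO$, whether $p^f$ kills $H^*(C\otimes D)$ can be read off from $C/p^{f+1}$. If it does, $H^*(C\otimes D)$ is the image of $p^f\colon H^*(C/p^f)\to H^*(C/p^{2f})$. Therefore $(H_1,I_1)\cong(H_2,I_2)$ as Hecke modules.

By Lemmas \ref{one} and \ref{two}, $H_1$ is an extension of a subquotient of $H^{d-1}\Phi_2(\partial)$ by a subquotient of $H^{d-1}\Phi_1(\partial)$. By \eqref{quotient}, it has a quotient $\cO/p$ with eigensystem $\rho_\fM\chi_N$. This contradicts Lemma \ref{contra}. \qed

\end{document}
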